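\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathcal{C}}
\def\O{\mathcal{O}}
\def\k{\mathbf{k}}
\def\one{\mathbf{1}}
\def\Z{\mathbb{Z}}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\Ext{\mathrm{Ext}}
\def\Vec{\mathrm{Vec}}
\def\Tr{\mathrm{Tr}}
\def\Br{\mathrm{Br}}
\def\Rep{\mathop{\mathrm{Rep}}\nolimits}
\def\FPdim{\mathop{\mathrm{FPdim}}\nolimits}

\begin{document}

\title[Tensor categories of prime dimension]{Tensor categories of prime dimension in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
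We prove that a finite tensor category of prime Frobenius-Perron dimension over an algebraically closed field of any characteristic is pointed. Consequently, every quasi-Hopf algebra of prime dimension over any field is commutative and cocommutative.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to prove that {\it a finite tensor category $\C$ of prime Frobenius-Perron dimension $p$ over an algebraically closed field $\k$ of any characteristic $q\ge 0$ is pointed}, i.e., all its simple objects are invertible (Theorem \ref{main}). It follows that a quasi-Hopf algebra of prime dimension over any field is commutative and cocommutative (Corollary \ref{qh}). Both statements appear as conjectures in \cite{E2}. It also follows that $\C$ is given by a group scheme of order $p$ with a $3$-cocycle, so that $\C=\Vec(\Z/p,\omega)$ whenever $q\ne p$ (Corollary \ref{list}).

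For Hopf algebras the result is due to Zhu \cite{Z} if $q=0$, and Ng and Wang \cite{NW} proved it if $q=2$ or $p<4q$. Etingof showed that a counterexample among Hopf algebras would satisfy $\frac{p}{q+2}>\max(\frac{14}{3},\min(9,\phi(p)))$ for a slowly growing function $\phi$, and that a counterexample among tensor categories would have at least four simple objects and $p\ge 37$ (\cite{E2}, Theorem 8.6, Proposition 7.1). Two cases were settled very recently. Guo, Li and Lu \cite{GLL} treated Hopf algebras in all characteristics, using the canonical element of $H\otimes H^*$ and the symmetry between $H$ and $H^*$. Etingof, Gelaki, Nikshych and Ostrik \cite{EGNO2} treated tensor categories in characteristic zero, using simple projective objects of the Drinfeld center. This left open tensor categories, and hence quasi-Hopf algebras, in positive characteristic (see \cite{EGNO2}, Remark 1.2). Our proof covers all cases, including $q=p$, and does not rely on these results.

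We work with the tube spaces $W(V,X)$ attached to pairs of objects of $\C$. They carry a canonical automorphism $\theta$, whose definition requires neither a fiber functor nor a pivotal structure. We prove three results about $\theta$ for an arbitrary integral finite tensor category, with Grothendieck ring $A$ and regular object $R$. First, the eigenvalues of $\theta$ are roots of unity whose orders divide a power of the number $\FPdim(A)$ introduced in \cite{E2}. Second, if $\FPdim(\C)\neq 0$ in $\k$, then the Brauer trace of $\theta$ on $W(R,X)$ is a nonnegative integer multiple of $\FPdim(\C)$. Third, if $\theta$ is unipotent then $A\otimes\k$ is local. For a non-pointed category of dimension $p$, the first two results force $\theta$ to be unipotent, and the third then gives a contradiction.

The closest earlier work is \cite{GLL}. For Hopf algebras our second result is a case of Theorem 2.1 there. That paper also contains the idea of computing Brauer traces by lifting matrices (rather than the Hopf algebra) and using tensor powers of the regular representation, as well as a cyclotomic count of eigenvalues like the one in Proposition \ref{unip}. The main new ingredient here is Proposition \ref{model}, which expresses $\theta$ on all the spaces $W(V^{\otimes n},X)$ through a single matrix despite the presence of an associator. The $n$-th roots of $\theta$ which occur there are analogs of the rotation operators in the theory of Frobenius-Schur indicators (\cite{KSZ,NS}), and for $q=0$ the resulting trace identity is of the same kind as the symmetry of secondary traces in \cite{BN}.

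Section 2 contains the definition and first properties of tube spaces, and Section 3 contains three lemmas about matrices. The matrix model for $\theta$ is constructed in Section 4 and used in Section 5 to prove the three results above. Sections 6 and 7 deal with tensor categories and quasi-Hopf algebras of dimension $p$.

\section{Tube spaces of a finite tensor category}

\subsection{Conventions}
We refer to \cite{EGNO} for the basics of finite tensor categories. Let $\C$ be such a category over $\k$, with Grothendieck ring $A$, simple objects $X_0=\one,\dots,X_{r-1}$ and their projective covers $P_i$. Set $d_X=\FPdim(X)$, $d_i=d_{X_i}$ and $N=\FPdim(\C)$. We suppress associativity isomorphisms and write $XY$, $V^n$ for $X\otimes Y$, $V^{\otimes n}$; juxtaposition of morphisms means composition. Projective objects of $\C$ are the same as injective ones, and they are stable under duality and under tensoring with any object.

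Through Section 5 we assume that $\C$ is integral, i.e., $d_i\in\Z$. Then $\C=\Rep H$ for a quasi-Hopf algebra $H$, and the regular object $R=\oplus_i d_iP_i$ has dimension $N$ and satisfies
\begin{equation}\label{reg}
YR\cong RY\cong d_YR,\qquad Y\in\C
\end{equation}
(\cite{EGNO}, Section 6.1). By duality, \eqref{reg} also holds for $R^*$.

Let $D$ be the greatest common divisor of the numbers $\FPdim(P_i)$. Then $\FPdim(A)=N/D$ (\cite{E2}, Proposition 2.4), and the reader may take this as the definition of $\FPdim(A)$. If $J_i$ is the injective hull of $X_i$, then $[R:X_i]=\dim\Hom(R,J_i)=\FPdim(J_i)$ is divisible by $D$. So there is a semisimple object $R_0$ with $[R]=D[R_0]$. It contains every $X_i$, and
\begin{equation}\label{R0}
[R_0]^n=\FPdim(A)^{n-1}[R_0],\qquad n\ge 1.
\end{equation}

\subsection{Tube spaces}
The following spaces are the morphism spaces of the tube category, or horizontal trace, of $\C$. This construction goes back to Ocneanu; see e.g. \cite{HK,MS}.

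\begin{definition} For $V,X\in\C$, the {\it tube space} $W(V,X)$ is the quotient of $\oplus_{Z\in\C}\Hom(ZV,XZ)$ by the relations
\begin{equation}\label{rel}
[(1_X\otimes u)g]=[g(u\otimes 1_V)],\qquad g:Z'V\to XZ,\quad u:Z\to Z'.
\end{equation}
We call the pair $(V,X)$ {\it admissible} if $V$ or $X$ is projective.
\end{definition}

Fix a projective generator $\Pi$ of $\C$ and let $B=\End(\Pi)$. The space
$$
K(V,X):=\Hom(\Pi V,X\Pi)
$$
is a $B$-bimodule via $b\cdot f\cdot b'=(1_X\otimes b)f(b'\otimes 1_V)$. For a bimodule $K$ we denote by $[B,K]$ the span of the elements $b\cdot f-f\cdot b$.

\begin{lemma}\label{basic} Let $(V,X)$ be admissible and $K=K(V,X)$. Then:

(i) $K$ is a projective bimodule, and $W(V,X)=K/[B,K]$.

(ii) $\dim W(V,X)=\sum_i[XX_iV^*:X_i]$. In particular,
$$
\dim W(R,X)=Nd_X,\qquad \dim W(V,R)=Nd_V.
$$

(iii) If $P$ is projective then the functors $W(P,-)$, $W(-,P)$ are exact.
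\end{lemma}

\begin{proof} The functor $T(Z)=XZV^*$ is exact and takes only projective values, and $\Hom(ZV,XZ')=\Hom(Z,T(Z'))$. Under the equivalence $\Hom(\Pi,-)$ between $\C$ and finite dimensional right $B$-modules, $T$ becomes $-\otimes_BK$. Hence $S\otimes^L_BK\otimes^L_BS'$ is concentrated in degree zero for every simple right module $S$ and simple left module $S'$. In other words, the higher Tor groups over $B\otimes B^{\rm op}$ of $K$ with all simple bimodules vanish. So $K$ is a projective bimodule.

Thus $T$ is a direct sum of functors $T_{ab}=\Hom(P_a,-)\otimes P_b$. We have $\Hom(Z,T_{ab}(Z'))=\Hom(P_a,Z')\otimes\Hom(Z,P_b)$. By the Yoneda lemma, composition identifies the corresponding quotient by the relations \eqref{rel} with $\Hom(P_a,P_b)$, whether $Z,Z'$ run over all of $\C$ or both equal $\Pi$. This proves (i). Since
$$
\dim\Hom(P_a,P_b)=[P_b:X_a]=\sum_i[T_{ab}(X_i):X_i],
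$$
it also proves the first formula in (ii), and the other two follow from \eqref{reg}. Finally, a short exact sequence in $\C$ is sent by $K(P,-)$ or $K(-,P)$ to a short exact sequence of projective bimodules, which splits. This gives (iii).
\end{proof}

\subsection{The twist}
If $f:ZV\to XZ$, then $1_X\otimes f$ is a morphism $(XZ)V\to X(XZ)$. This operation preserves \eqref{rel}, so it defines an operator
$$
\theta:W(V,X)\to W(V,X),\qquad \theta[f]=[1_X\otimes f],
$$
which we call the {\it twist}. Clearly $\theta=1$ if $X=\one$.

\begin{lemma}\label{twist} The twist is natural in $V$ and $X$, and is invertible if $(V,X)$ is admissible. For $m:\Pi V\to\Pi$ and $e:\Pi\to X\Pi$ one has
\begin{equation}\label{swap}
\theta[em]=[(1_X\otimes m)(e\otimes 1_V)].
\end{equation}
\end{lemma}

\begin{proof} Naturality in $V$ is clear. Relation \eqref{rel} with $u=f$ and $g=1_{XZV}$ gives $\theta[f]=[f\otimes 1_V]$, which implies naturality in $X$. Relation \eqref{rel} with $u=e$ and $g=1_X\otimes m$ gives \eqref{swap}.

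Given $f:ZV\to XZ$, let
$$
u={\rm coev}_X\otimes 1_Z:Z\to XX^*Z,\quad
f'=({\rm ev}_X\otimes 1_Z)(1_{X^*}\otimes f):X^*ZV\to Z.
$$
Then $\theta[uf']=[(1_X\otimes u)(1_X\otimes f')]=[(1_X\otimes f')(u\otimes 1_V)]=[f]$ by \eqref{rel} and rigidity. So $\theta$ is surjective, hence invertible in the admissible case, where $W(V,X)$ is finite dimensional.
\end{proof}

Multiplicities of eigenvalues will always mean algebraic multiplicities. By Lemmas \ref{basic} and \ref{twist}, if $P$ is projective then the multiplicity of a given eigenvalue of $\theta$ on $W(P,Y)$, or on $W(Y,P)$, is an additive function of the class $[Y]\in A$. We refer to this property as {\it additivity}.

\begin{lemma}\label{gen} Let $V,P$ be projective and $\pi:P\to X$ be an epimorphism. Then every eigenvalue of $\theta$ on $W(V,X)$ is an eigenvalue of $\theta$ on $W(P,X)$.
\end{lemma}

\begin{proof} Let $f:ZV\to XZ$. Since $ZV$ is projective, $f=(\pi\otimes 1_Z)f'$ for some $f':ZV\to PZ$. Define $\gamma:W(P,X)\to W(V,X)$ by
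$$
\gamma[g]=[(g\otimes 1_Z)(1_{Z'}\otimes f')],\qquad g:Z'P\to XZ'.
$$
This is well defined, as it takes the relation \eqref{rel} for $u$ to the relation for $u\otimes 1_Z$. It commutes with $\theta$ by the definition of $\theta$, and $\gamma[\pi]=[f]$ (take $Z'=\one$). So the minimal polynomial of $\theta$ on $W(P,X)$ annihilates every $[f]$.
\end{proof}

\begin{example}\label{hopf} Let $\C=\Rep H$ for a Hopf algebra $H$, so $R=H$. Sending $[f]$ to the function $h\mapsto\Tr_Z\big((1\otimes h)f(-\otimes 1)\big)$ identifies $W(H,X)$ with $\Hom_\k(H,X)=X\otimes H^*$, and $(\theta\varphi)(h)=h_{(1)}\varphi(h_{(2)})$. So $\theta$ is the action of the canonical element of $H\otimes H^*$, which is the operator studied in \cite{GLL}.
\end{example}

\section{Auxiliary lemmas}

If $q>0$, let $\O$ be the ring of Witt vectors of $\k$, and $\widehat x\in\O$ the Teichm\"uller lift of $x\in\k$. The {\it Brauer trace} of a square matrix $f$ over $\k$ with eigenvalues $x_i$ is $\Br(f):=\sum_i\widehat x_i$. For sequences $a_n,b_n\in\O$, $n\ge 1$, we write $a_n\approx b_n$ if $a_n\equiv b_n$ modulo $q^{j+1}$ whenever $q^j$ divides $n$. If $q=0$, we set $\O=\k$, $\widehat x=x$, $\Br=\Tr$, and $\approx$ means equality. In both cases $\O$ is a domain of characteristic zero.

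The first lemma is standard (cf. \cite{GLL}, Lemma 3.1).

\begin{lemma}\label{lift} If $\widetilde f$ is any lift of $f$ to $\O$, then $\Tr(\widetilde f^{\,n})\approx\Br(f^n)$.
\end{lemma}

\begin{proof} We may assume that $q>0$ and, replacing $f$ by a power, that $n=q^j$. Write $\Tr(\widetilde f^{\,n})$ as a sum over closed paths of length $n$, and group the paths into orbits under rotation. An orbit of size $q^i$ contributes $q^iw^{q^{j-i}}$, where $w$ is a product of entries of $\widetilde f$. Modulo $q^{j+1}$ this depends only on $w$ modulo $q$. So $\Tr(\widetilde f^{\,n})$ modulo $q^{j+1}$ is independent of the lift. It remains to conjugate $f$ to triangular form and to lift its entries to their Teichm\"uller representatives.
\end{proof}

\begin{lemma}\label{vand} Suppose that $\Br(f^n)\approx cd^n$, where $c\in\O$, $d\in\Z$. Then $f$ has no eigenvalues other than $0$ and $d$. If $d\ne 0$ in $\k$, then the multiplicity of the eigenvalue $d$ equals $c$; in particular, $c\in\Z_{\ge 0}$.
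\end{lemma}

\begin{proof} For $x\in\k^\times$ let $c_x$ be the multiplicity of $x$ as an eigenvalue of $f$, minus $c$ if $x=d$ in $\k$. Lemma \ref{lift} for $1$ by $1$ matrices gives $d^n\approx\widehat d^{\,n}$. Hence $\sum_xc_x\widehat x^{\,n}\approx 0$, where the sum has finitely many terms, say $s$. If $q>0$, take $n=q^j,2q^j,\dots,sq^j$. The resulting Vandermonde matrix is invertible over $\O$, since the elements $x^{q^j}$ are distinct and nonzero. So $c_x$ is divisible by $q^{j+1}$ for all $j$, i.e., $c_x=0$. If $q=0$, use $n=1,\dots,s$.
\end{proof}

\begin{lemma}\label{field} Let $F$ be a finitely generated field, $\lambda\in F^\times$, and $\mu,\nu$ positive integers. Suppose that for every $n\ge 1$ there is a matrix $\Psi_n$ over $F$ such that $\lambda$ is an eigenvalue of $\Psi_n^n$ of multiplicity $\mu\nu^{n-1}$. Then $\lambda$ is a root of unity whose order divides a power of $\nu$.
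\end{lemma}

\begin{proof} Recall that $F^\times$ is the product of a finite group and a free abelian group. (Indeed, $F$ is the fraction field of a finitely generated normal domain, whose group of units is finitely generated and whose group of principal divisors is free.)

Restricting to the generalized eigenspace, we may assume that $\Psi_n$ has size $\mu\nu^{n-1}$ and all its eigenvalues $x$ satisfy $x^n=\lambda$. Then $\lambda^{\mu\nu^{n-1}}=\det(\Psi_n)^n$. So $\lambda$ is an $n$-th power in $F$ for every prime $n$ not dividing $\mu\nu$, and hence is a root of unity.

Let $\ell$ be a prime dividing the order of $\lambda$, and take $n=\ell^j$. Then every eigenvalue $x$ of $\Psi_n$ has order divisible by $\ell^{j+1}$. So $F(x)$ contains the extension $F_j$ of $F$ generated by a primitive $\ell^{j+1}$-th root of unity. Thus $[F_j:F]$ divides the degree of every irreducible factor of the characteristic polynomial of $\Psi_n$, and therefore divides $\mu\nu^{n-1}$. Now $[F_j:F]$ divides $(\ell-1)\ell^j$, and it tends to infinity with $j$ because each $F_j$ contains only finitely many roots of unity. So it is divisible by arbitrarily high powers of $\ell$, which forces $\ell$ to divide $\nu$.
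\end{proof}

\section{A matrix model for the twist}

Fix an admissible pair $(V,X)$ and consider the $B$-bimodules
$$
E=K(\one,X)=\Hom(\Pi,X\Pi),\qquad M=K(V,\one)=\Hom(\Pi V,\Pi).
$$
If $\mathcal F$ is a linear contravariant functor from $\C$ to vector spaces, then the natural map $\mathcal F(\Pi)\otimes_B\Hom(Z,\Pi)\to\mathcal F(Z)$ is an isomorphism for $Z=\Pi$, hence for all projective $Z$. Taking $\mathcal F(Z)=\Hom(ZV^{n-1},X\Pi)$ and $Z=\Pi V$, we obtain by induction isomorphisms of bimodules
\begin{equation}\label{factor}
E\otimes_BM\otimes_B\dots\otimes_BM\cong K(V^n,X),
\end{equation}
given by $e\otimes m_1\otimes\dots\otimes m_n\mapsto e(m_1*\dots*m_n)$, where
$$
m_1*\dots*m_n:=m_1(m_2\otimes 1_V)\cdots(m_n\otimes 1_{V^{n-1}}):\ \Pi V^n\to\Pi.
$$

Regard $E\otimes M$ (tensor product over $\k$) as a bimodule via the left action on $E$ and the right action on $M$. By \eqref{factor}, the composition map $E\otimes M\to K(V,X)$ is surjective. Since $K(V,X)$ is a projective bimodule, this map has a section $s$ which is a {\it bimodule} homomorphism. Define
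$$
\Phi:M\otimes E\to E\otimes M,\qquad \Phi(m\otimes e)=s\big((1_X\otimes m)(e\otimes 1_V)\big).
$$
Then for $b\in B$ we have
\begin{equation}\label{bal}
\begin{gathered}
\Phi(b\cdot m\otimes e)=b\cdot\Phi(m\otimes e),\qquad \Phi(m\otimes e\cdot b)=\Phi(m\otimes e)\cdot b,\\
\Phi(m\cdot b\otimes e)=\Phi(m\otimes b\cdot e).
\end{gathered}
\end{equation}
For $n\ge 1$ define an operator $\Psi_n$ on $E\otimes M^{\otimes n}$ by
$$
\Psi_n(e\otimes m_1\otimes\dots\otimes m_n)=\Phi(m_n\otimes e)\otimes m_1\otimes\dots\otimes m_{n-1}.
$$
Let $\Phi_j$ be the operator $e\otimes m\mapsto\Phi(m\otimes e)$ acting in $E$ and the $j$-th copy of $M$. Then
\begin{equation}\label{row}
\Psi_n^n=\Phi_1\Phi_2\cdots\Phi_n.
\end{equation}
Finally, let $L\in\End_\k(E)$ be the partial trace over $M$ of $\Phi_1\in\End_\k(E\otimes M)$.

\begin{proposition}\label{model} (i) The nonzero eigenvalues of $\Psi_n^n$ are the eigenvalues of $\theta$ on $W(V^n,X)$, with the same multiplicities.

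(ii) One has $\Br(\theta|_{W(V^n,X)})\approx\Br(L^n)$.

(iii) If $X$ is projective, then $L$ annihilates $[B,E]$ and induces on $E/[B,E]=W(\one,X)$ the operator $L_V:[f]\mapsto[f\otimes 1_V]$.
\end{proposition}

\begin{proof} (i) By \eqref{factor} and Lemma \ref{basic}(i), $W(V^n,X)$ is the quotient of $E\otimes M^{\otimes n}$ by $I=I_0+\dots+I_n$, where $I_j$ is spanned by the following elements (the factors not shown are the same in both terms):
\begin{align*}
&e\cdot b\otimes m_1\otimes\cdots\ -\ e\otimes b\cdot m_1\otimes\cdots &&(j=0),\\
&\cdots\otimes m_j\cdot b\otimes m_{j+1}\otimes\cdots\ -\ \cdots\otimes m_j\otimes b\cdot m_{j+1}\otimes\cdots &&(0<j<n),\\
&e\otimes\cdots\otimes m_n\cdot b\ -\ b\cdot e\otimes\cdots\otimes m_n &&(j=n).
\end{align*}
The first two identities in \eqref{bal} show that $\Psi_n(I_j)\subset I_{j+1}$ for $j<n$, and the third shows that $\Psi_n(I_n)=0$. So $\Psi_n$ preserves $I$ and is nilpotent on it. As $\theta$ is invertible, it remains to check that $\Psi_n^n$ induces $\theta$ on the quotient.

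Write $\Phi_1\cdots\Phi_n(e\otimes m_1\otimes\dots\otimes m_n)=\sum e'\otimes m_1'\otimes\dots\otimes m_n'$. By \eqref{swap} and \eqref{row}, it suffices to prove that
$$
\sum e'(m_1'*\dots*m_n')=(1_X\otimes(m_1*\dots*m_n))(e\otimes 1_{V^n}).
$$
For $n=1$ this is the definition of $\Phi$. For $n>1$, let $\sum e''\otimes m_1\otimes m_2'\otimes\dots\otimes m_n'$ be the result of applying $\Phi_2\cdots\Phi_n$. By the case $n=1$, the left hand side equals
$$
(1_X\otimes m_1)\Big(\sum e''(m_2'*\dots*m_n')\otimes 1_V\Big),
$$
and the claim follows by induction.

(ii) If $\Phi_1=\sum_a\alpha_a\otimes\beta_a$ on $E\otimes M$, then $L=\sum_a\Tr(\beta_a)\alpha_a$, and \eqref{row} gives
$$
\Tr(\Psi_n^n)=\sum_{a_1,\dots,a_n}\Tr(\alpha_{a_1}\cdots\alpha_{a_n})\Tr(\beta_{a_1})\cdots\Tr(\beta_{a_n})=\Tr(L^n).
$$
This computation is valid for any matrix $\Phi$ over any commutative ring. So choose bases of $E$ and $M$ and lift the matrix of $\Phi$ to $\O$ arbitrarily. We obtain lifts $\widetilde\Psi_n$, $\widetilde L$ of $\Psi_n$, $L$ with $\Tr(\widetilde\Psi_n^n)=\Tr(\widetilde L^n)$. Now apply Lemma \ref{lift} to both sides and use (i).

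(iii) By \eqref{bal}, $L(b\cdot e)$ and $L(e\cdot b)$ are the partial traces over $M$ of the maps $m\mapsto\Phi(m\cdot b\otimes e)$ and $m\mapsto\Phi(m\otimes e)\cdot b$. They are equal by cyclicity of the trace, so $L$ annihilates $[B,E]$.

The operator $L_V$ is well defined, since tensoring with $1_V$ on the right preserves the relations defining $W(\one,X)$. As $\Pi V$ is projective, we can write $1_{\Pi V}=\sum_au_am_a$ with $m_a\in M$ and $u_a:\Pi\to\Pi V$. Fix $e\in E$ and let $\Phi(m_a\otimes e)=\sum_ce_{ac}\otimes m_{ac}$. Any $m\in M$ equals $\sum_a(mu_a)\cdot m_a$, where $mu_a\in B$. So by \eqref{bal}
$$
\Phi(m\otimes e)=\sum_{a,c}(mu_a)\cdot e_{ac}\otimes m_{ac},\quad\text{hence}\quad
L(e)=\sum_{a,c}(m_{ac}u_a)\cdot e_{ac}.
$$
Using \eqref{rel} twice, we get in $W(\one,X)$
\begin{align*}
[L(e)]&=\sum_{a,c}[e_{ac}m_{ac}u_a]=\sum_a[(1_X\otimes m_a)(e\otimes 1_V)u_a]\\
&=\sum_a[(e\otimes 1_V)u_am_a]=[e\otimes 1_V],
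\end{align*}
as required.
\end{proof}

\section{Eigenvalues of the twist}

\begin{theorem}\label{order} If $(V,X)$ is admissible, then every eigenvalue of $\theta$ on $W(V,X)$ is a root of unity whose order divides a power of $\FPdim(A)$, and hence a power of $\FPdim(\C)$.
\end{theorem}

\begin{proof} Let $\lambda$ be such an eigenvalue. If $V$ is projective, then $W(V,X)$ is a quotient of $W(V,P)$ for some projective $P$, so we may assume that $X$ is projective. Since $R_0$ contains all simple objects, additivity shows that $\lambda$ occurs in $W(R_0,X)$, say with multiplicity $\mu$. By \eqref{R0} and additivity, it occurs in $W(R_0^n,X)$ with multiplicity $\mu\FPdim(A)^{n-1}$.

Now apply Proposition \ref{model}(i) to the pair $(R_0,X)$. All the matrices $\Psi_n$ are defined over the field $F$ generated by $\lambda$ and the entries of the single matrix $\Phi$. So the statement follows from Lemma \ref{field}.
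\end{proof}

\begin{remark} Theorem \ref{order} is related to Vafa's theorem (\cite{E1}) and to the fact that the exponent of a semisimple Hopf algebra over $\mathbb C$ divides the cube of its dimension (\cite{EG}). These are also proved using determinants.
\end{remark}

\begin{theorem}\label{trace} If $N\ne 0$ in $\k$, then $\Br(\theta|_{W(R,X)})\in N\Z_{\ge 0}$ for every $X\in\C$.
\end{theorem}

\begin{proof} Denote this Brauer trace by $t$. Since $R^n\cong N^{n-1}R$, the Brauer trace of $\theta$ on $W(R^n,X)$ is $N^{n-1}t$. So Proposition \ref{model}(ii) for the pair $(R,X)$ gives $\Br(L^n)\approx(t/N)N^n$, where $t/N\in\O$. By Lemma \ref{vand}, $t/N\in\Z_{\ge 0}$.
\end{proof}

\begin{theorem}\label{local} Suppose that $\theta$ is unipotent on $W(R,R)$. Then $[V]-d_V$ is nilpotent in $A\otimes\k$ for every $V\in\C$.
\end{theorem}

\begin{proof} By additivity, $\theta$ is unipotent on $W(V^n,R)$, which has dimension $Nd_V^n$. So Proposition \ref{model}(ii) for the pair $(V,R)$ gives $\Br(L^n)\approx Nd_V^n$. By Proposition \ref{model}(iii), $L$ has the same nonzero eigenvalues, with multiplicities, as the operator $L_V$ on the $N$-dimensional space $W(\one,R)$. Therefore Lemma \ref{vand} shows that all $N$ eigenvalues of $L_V$ equal $d_V$, whether or not $d_V=0$ in $\k$. Thus
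\begin{equation}\label{nil}
(L_V-d_V)^N=0.
\end{equation}

Realize $\C$ as $\Rep H$. Since $R$ contains the injective hull of $\one$, there is an embedding $\iota:\one\to R$. Choose a linear function $\xi:R\to\k$ with $\xi\iota=1$, and define $\kappa:W(\one,R)\to H^*$ by
$$
\kappa[f](h)=\Tr_Z\big(h\,(\xi\otimes 1_Z)f\big),\qquad f:Z\to RZ,\quad h\in H.
$$
This respects \eqref{rel}, because the morphisms $u$ commute with $h$. We have $L_V^n[\iota]=[\iota\otimes 1_{V^n}]$, and $\kappa$ sends this element to the character of the $H$-module $V^n$. Hence by \eqref{nil} the element $([V]-d_V)^N\in A\otimes\k$ has zero character. The characters of simple $H$-modules are linearly independent over $\k$, so this element is zero.
\end{proof}

Note that the conclusion of Theorem \ref{local} means that $A\otimes\k$ is local: the kernel of $\FPdim:A\otimes\k\to\k$ is an ideal spanned by nilpotent elements, so it is nilpotent.

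\begin{corollary} If $q>0$ and $\FPdim(A)$ is a power of $q$, then $A\otimes\k$ is local.
\end{corollary}

\begin{proof} The field $\k$ has no nontrivial roots of unity of $q$-power order, so this follows from Theorems \ref{order} and \ref{local}.
\end{proof}

\section{Tensor categories of dimension $p$}

Now let $\C$ be any finite tensor category over $\k$ whose Frobenius-Perron dimension is a prime $p$. The next lemma is known (see \cite{E2}, Section 7, and \cite{EGNO2}, Proposition 2.1). We include a proof to make clear that the characteristic plays no role.

\begin{lemma} The category $\C$ is integral.
\end{lemma}

\begin{proof} Let $\sigma$ be an automorphism of $\overline{\mathbb Q}$. As $d_i$ is the Frobenius-Perron eigenvalue of an integer matrix, $|\sigma(d_i)|\le d_i$. Applying $\sigma$ to the equality $p=\sum_{i,j}[P_i:X_j]d_id_j$ and using that $[P_i:X_i]>0$, we get $\sigma(d_i)=\epsilon_id_i$ with $\epsilon_i=\pm1$.

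Suppose $\epsilon_j=-1$ for some $j$. The element $\rho=\sum_id_i[P_i]$ of $A\otimes\overline{\mathbb Q}$ satisfies $[X_j]\rho=d_j\rho$, so $[X_j]\sigma(\rho)=-d_j\sigma(\rho)$. Taking dimensions, we find that $\sum_i\epsilon_id_i\FPdim(P_i)=0$, i.e.,
$$
\sum_{i:\,\epsilon_i=-1}d_i\FPdim(P_i)=p/2.
$$
The left hand side is an algebraic integer, so $p=2$. But then $d_j=1$, which contradicts $\epsilon_j=-1$.
\end{proof}

\begin{lemma}\label{simple} Suppose $\C$ is not pointed. Then:

(i) $d_i\ge 2$ for $i\ne 0$, and $\Ext^1(\one,\one)=0$.

(ii) If $U\ne\one$ is simple, then every simple object is a composition factor of some $U^n$.
\end{lemma}

\begin{proof} The dimension of a tensor subcategory of $\C$ divides $p$ (\cite{EGNO}, Theorem 7.17.6), and a proper subcategory has smaller dimension. So the only tensor subcategories are $\Vec$ and $\C$. Applying this to the subcategory of objects with invertible composition factors, we get (i).

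To prove (ii), let $S(U)$ be the set of composition factors of the objects $U^n$, $n\ge 0$. Write $[R]=y+z$, where $y$ is supported on $S(U)$ and $z$ on its complement. Then $y[U]+z[U]=d_Uy+d_Uz$. The element $y[U]$ is supported on $S(U)$ and has the same dimension as $d_Uy$, so $z[U]$ involves no element of $S(U)$. Since $U^*$ occurs in $R$ and $\one$ occurs in $U^*U$, it follows that $U^*\in S(U)$. In the same way $Y^*\in S(Y)\subset S(U)$ for all $Y\in S(U)$. Hence the objects with composition factors in $S(U)$ form a tensor subcategory, which must be $\C$.
\end{proof}

\begin{proposition}\label{unip} If $\C$ is not pointed, then $\theta$ is unipotent on $W(R,R)$.
\end{proposition}

\begin{proof} By Theorem \ref{order}, the eigenvalues of $\theta$ have $p$-power order. This proves the statement for $q=p$, so let $q\ne p$. Suppose the statement is false. By additivity, $\theta$ is not unipotent on $W(R,X)$ for some simple object $X=X_k$, and necessarily $X\ne\one$.

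We first show that $\theta$ has at least $p$ distinct eigenvalues on $W(R,X)$. Let $\zeta\in\k$ be a root of unity of order $p^a$, $a\ge1$, such that all the eigenvalues are powers of $\zeta$. For $0\le j<p^a$ let $\mu_j$ be the multiplicity of $\zeta^j$. By Theorem \ref{trace}, $t:=\sum_j\mu_j\widehat\zeta^{\,j}$ is a nonnegative integer. So the polynomial $\sum_j\mu_jx^j-t$ is divisible by the cyclotomic polynomial $\sum_{i=0}^{p-1}x^{ip^{a-1}}$, with quotient of degree $<p^{a-1}$. This means that the sequence
$$
\mu_0-t,\ \mu_1,\ \dots,\ \mu_{p^a-1}
$$
is periodic with period $p^{a-1}$. By assumption $\mu_j>0$ for some $j\ne 0$. As $t\ge 0$, we get $\mu_{j'}>0$ for all $p$ indices $j'$ congruent to $j$ modulo $p^{a-1}$, as claimed.

Lemma \ref{gen} now gives $\dim W(P_k,X)\ge p$. On the other hand,
$$
\sum_jd_j\dim W(P_j,X)=\dim W(R,X)=pd_k.
$$
Therefore $W(P_j,X)=0$ for all $j\ne k$. But by Lemma \ref{basic}(ii),
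$$
\dim W(P_j,X)=\sum_i\dim\Hom(P_iP_j,XX_i)=\sum_i[{}^*\!P_i\,XX_i:X_j].
$$
So for every $i$, all composition factors of ${}^*\!P_i\,XX_i$ are isomorphic to $X$. Take $X_i=X^*$. Then $X$ is a subobject of ${}^*\!P_i$, so all composition factors of $XXX^*$ are isomorphic to $X$.

The object $XX^*$ has a composition factor $U\ne\one$. Indeed, otherwise by Lemma \ref{simple}(i) it would be a direct sum of $d_X^2>1$ copies of $\one$, whereas $\Hom(\one,XX^*)=\k$. By the above, all composition factors of $XU$, and hence of every $XU^n$, are isomorphic to $X$. By Lemma \ref{simple}(ii), the same is then true for $XX^*$. This is a contradiction, since $XX^*$ contains $\one$.
\end{proof}

\begin{theorem}\label{main} Every finite tensor category of prime Frobenius-Perron dimension over an algebraically closed field of any characteristic is pointed.
\end{theorem}

\begin{proof} Suppose $\C$ is not pointed. Then $r\ge 2$. Let $X$ be a nontrivial simple object of the smallest dimension $d$, so $d\ge 2$ by Lemma \ref{simple}(i). By Proposition \ref{unip} and Theorem \ref{local}, the elements $[R]-p$ and $[X]-d$ are nilpotent in $A\otimes\k$.

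If $q\ne p$, then $[R]$ is invertible in $A\otimes\k$. Since $([X]-d)[R]=0$, we get $[X]=d[\one]$ in $A\otimes\k$. This is impossible, as $[X]$ and $[\one]$ are distinct basis elements.

If $q=p$, take the trace of multiplication by $[X]$ on $A\otimes\k$. We get
$$
\sum_i[XX_i:X_i]\equiv rd\pmod p.
$$
The term with $i=0$ is zero, and each of the other terms is between $0$ and $d$. So the left hand side is a nonnegative integer less than $rd$. But
$$
rd\le (r-1)d^2<\sum_id_i\FPdim(P_i)=p,
$$
so the congruence cannot hold.
\end{proof}

\section{Quasi-Hopf algebras of dimension $p$}

\begin{corollary}\label{qh} Every quasi-Hopf algebra $H$ of prime dimension $p$ over any field is commutative and cocommutative.
\end{corollary}

\begin{proof} We may assume that the field is algebraically closed. By Theorem \ref{main}, $\Rep H$ is pointed, so $p=r\dim P_0$. If $r=p$ then $H=\k^p$ is commutative. If $r=1$ then $H$ is local, with radical $J=\ker\varepsilon$. As in \cite{E2}, Example 2.6, consider the associated graded algebra ${\rm gr}(H)$ for the radical filtration. The associator has leading term $1$, so ${\rm gr}(H)$ is a Hopf algebra of dimension $p$, in which the elements of $J/J^2$ are primitive. A nonzero element of $J/J^2$ generates a Hopf subalgebra, whose dimension divides $p$ by the Nichols-Zoeller theorem \cite{NZ}. Hence it generates ${\rm gr}(H)$. So $H$ is generated by one element and is again commutative.

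Since $H$ is commutative, its associator is central, so its coproduct is coassociative. Also the elements $\alpha,\beta$ in the antipode axioms are central and invertible, so $H$ is a Hopf algebra. Thus $H={\rm Fun}(G)$ for a group scheme $G$ of order $p$. Such a group scheme is commutative (\cite{TO}, Theorem 1), so $H$ is cocommutative.
\end{proof}

\begin{corollary}\label{list} The finite tensor categories of prime Frobenius-Perron dimension $p$ over $\k$ are exactly the representation categories of the Hopf algebras ${\rm Fun}(G)$ with associator given by a $3$-cocycle $\omega:G^3\to\mathbb G_m$, where $G=\Z/p$, or $q=p$ and $G$ is $\mu_p$ or $\alpha_p$. In particular, if $q\ne p$ then every such category is semisimple and equivalent to $\Vec(\Z/p,\omega)$.
\end{corollary}

\begin{proof} Such a category is integral, so it is $\Rep H$ for a quasi-Hopf algebra $H$ of dimension $p$. By the previous proof, $H={\rm Fun}(G)$. The associator is an invertible function on $G^3$, and the pentagon axiom is the cocycle condition. Finally, the group schemes listed are the only ones of order $p$ over $\k$ (\cite{TO}). The converse is clear.
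\end{proof}

\begin{remark} Etingof and Nikshych \cite{EN} proved that in characteristic zero a finite tensor category whose dimension is a product of two distinct primes is semisimple. The results of Section 5 apply to integral categories of such dimension in any characteristic, but the count in Proposition \ref{unip} uses that $N$ is prime. We do not know whether the result of \cite{EN} holds in every characteristic not dividing the dimension.
\end{remark}

\begin{thebibliography}{EGNO2}

\bibitem[BN]{BN} D. Ben-Zvi, D. Nadler, Secondary traces, arXiv:1305.7177.

\bibitem[E1]{E1} P. Etingof, On Vafa's theorem for tensor categories, Math. Res. Lett. 9 (2002), 651--657.

\bibitem[E2]{E2} P. Etingof, Frobenius-Perron dimensions of integral $\Z_+$-rings and applications, arXiv:1812.06556.

\bibitem[EG]{EG} P. Etingof, S. Gelaki, On the exponent of finite-dimensional Hopf algebras, Math. Res. Lett. 6 (1999), 131--140.

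\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, Tensor categories, Mathematical Surveys and Monographs 205, AMS, 2015.

\bibitem[EGNO2]{EGNO2} P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, Tensor categories of prime Frobenius-Perron dimension, arXiv:2612.45644.

\bibitem[EN]{EN} P. Etingof, D. Nikshych, Tensor categories of Frobenius-Perron dimension $pq$, arXiv:2612.48448.

\bibitem[GLL]{GLL} X. Guo, Y. Li, W. Lu, A cyclic trace formula and the classification of Hopf algebras of prime dimension, arXiv:2612.40999.

\bibitem[HK]{HK} L. Hardiman, A. King, Decomposing the tube category, arXiv:1806.01800.

\bibitem[KSZ]{KSZ} Y. Kashina, Y. Sommerh\"auser, Y. Zhu, On higher Frobenius-Schur indicators, Mem. Amer. Math. Soc. 181 (2006), no. 855.

\bibitem[MS]{MS} Y. Mousaaid, A. Savage, Affinization of monoidal categories, arXiv:2010.13598.

\bibitem[NS]{NS} S.-H. Ng, P. Schauenburg, Congruence subgroups and generalized Frobenius-Schur indicators, Comm. Math. Phys. 300 (2010), 1--46.

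\bibitem[NW]{NW} S.-H. Ng, X. Wang, Hopf algebras of prime dimension in positive characteristic, arXiv:1810.00476.

\bibitem[NZ]{NZ} W. Nichols, M. B. Zoeller, A Hopf algebra freeness theorem, Amer. J. Math. 111 (1989), 381--385.

\bibitem[TO]{TO} J. Tate, F. Oort, Group schemes of prime order, Ann. Sci. \'Ecole Norm. Sup. (4) 3 (1970), 1--21.

\bibitem[Z]{Z} Y. Zhu, Hopf algebras of prime dimension, Internat. Math. Res. Notices 1994, no. 1, 53--59.

\end{thebibliography}

\end{document}
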